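# Efimov's law for an arbitrary number of particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles in $\mathbb R^d$ with arbitrary masses, spins and statistics, whose interactions are bounded and fall off like $|x|^{-2-\delta}$. Nothing is assumed about the subsystems, which may have resonances or bound states at the lowest threshold $\Sigma$. It is proved that the number of eigenvalues below $\Sigma-\epsilon$, divided by $|\ln\epsilon|$, has a finite limit as $\epsilon\to+0$. The limit is given by the negative eigenvalues of a self-adjoint operator with compact resolvent, the hyperangular Hamiltonian at infinity. Additionally, we prove that $\Sigma$ is an eigenvalue of at most finite multiplicity.

## I. Introduction

In 1970 Efimov [1] found that three particles with short-range forces can have infinitely many bound states if two of the pairs have a zero energy resonance. Proofs were given in [2–4]. Sobolev [5] established the quantitative form of the effect, which we call Efimov's law: the number of eigenvalues below $-\epsilon$ is asymptotically proportional to $|\ln\epsilon|$.

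For $N\ge4$ the known theorems restrict the subsystems. Amado and Greenwood [6] argued that four or more bosons show no such effect. Vugal'ter and Zhislin proved finiteness of the discrete spectrum when the virtual levels are confined to two fixed clusters (see [7] and Sec. II of [8]). Gridnev [8] proved it when only subsystems of $N-1$ particles are critical, which settles the case of four bosons, and asked what happens without this restriction. His theorem was extended in [9]. The effect for three clusters is the subject of [10], but see [11]. Infinite series of levels were also predicted for four and five particles with Fermi statistics [12, 13], and proved to exist for four particles in the plane [14]. We know of no general bound on the rate of accumulation for $N\geq 4$. The obstacle, as pointed out in [8], is the threshold behavior of subsystems with three or more particles.

The aim of this paper is to prove Efimov's law for all $N$, with no condition on the subsystems. We argue by induction over subsystems, and the main difficulty is to show that their zero energy solutions have a limiting shape at infinity. A solution that just fails to be square integrable produces corrections that are not integrable in $t=\ln|x|$. If these corrections oscillated, they could keep rotating a degenerate resonance of a larger subsystem, and no limit would exist. To exclude this we show that every relevant quantity is, up to $O(t^{-k})$ for any $k$, an analytic function of finitely many non-oscillating functions.

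Besides the IMS formula [15] and the Birman–Schwinger principle, the proof adapts multilevel decompositions [16] and the weighted Fredholm theory on cylinders [17]. It also uses o-minimal geometry [18, 19] and Hardy fields [20, 21].

Sec. II states the result, and Sec. III introduces the class of functions used in the induction. In Sec. IV states of finite energy are expanded in virtual levels of the subsystems. Sec. V constructs the operator at infinity and counts the eigenvalues. Sec. VI contains the induction step, and Sec. VII concludes the proof. The Appendix treats the differential equations that arise.

We use the following notation. $\#(\mathrm{evs}(H)<\lambda)$ counts eigenvalues with multiplicity, and $H[u]=(u,Hu)$. The function $\langle x\rangle$ is smooth, positive and radial, equals $|x|$ for $|x|\ge\frac12$, and has gradient at most 1. We set
$$\tau=\ln\langle x\rangle,\qquad \|u\|_\gamma=\|\langle x\rangle^{-1-\gamma}u\|.$$
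The Hilbert space with norm $\|\cdot\|_0$ is $\mathcal H$. We fix smooth real functions $\zeta_t(x)=\zeta(e^{-t}|x|)$, supported in $e^t/2\le|x|\le e^t$, with $\int\zeta_t^2\,dt=1$. Finally, $\chi_t=\int_{-\infty}^t\zeta_s^2\,ds$ and $\chi_t(0)=1$.

## II. Main Result and Discussion

Let $X$ be the configuration space of $N\geq2$ particles in $\mathbb R^d$, $d\ge1$, with the center of mass removed. The metric is such that the kinetic energy is $-\Delta$. For a partition $a$ into clusters, $x^a\in X^a$ denotes the internal coordinates and $x_a\in X_a=(X^a)^\perp$ the intercluster coordinates. We write $b\subset a$ if $b$ refines $a$. The finest and coarsest partitions are $0$ and $1$.

Wave functions take values in a finite-dimensional spin space. The group $G$ of permutations of identical particles acts on $X$, and acts on the spin space by any unitary representation. We work with $G$-invariant wave functions, which covers bosons, fermions, distinguishable particles and mixtures. The Hamiltonian is
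$$H=-\Delta+\sum_aV_a(x^a),\qquad |V_a(x^a)|\le C\langle x^a\rangle^{-2-\delta},\quad\delta>0. \tag{1}$$
Here the $V_a$ are measurable Hermitian matrices that are permuted by $G$. Many-body forces are allowed, and $V_0$ is a constant. Let $\Sigma=\inf\sigma_{ess}(H)$.

**Theorem 1.** *There is a sequence $\lambda_1\le\lambda_2\le\dots$, finite or tending to infinity, such that for every $\mu\in\mathbb R$*
$$\lim_{\epsilon\to+0}\frac{\#\bigl(\mathrm{evs}(H-\mu\langle x\rangle^{-2})<\Sigma-\epsilon\bigr)}{|\ln\epsilon|}=\frac1{2\pi}\sum_{\lambda_j<\mu}\sqrt{\mu-\lambda_j}. \tag{2}$$
*For $\mu<\lambda_1$ the number of eigenvalues below $\Sigma$ is finite. Besides, the solutions of $H\psi=\Sigma\psi$ with $\langle x\rangle^{-1}\psi\in L^2$ form a finite-dimensional space.*

Setting $\mu=0$ gives

**Corollary 1.** *If $\lambda_1>0$, then $H$ has finitely many eigenvalues below $\Sigma$. If $\lambda_1=0$, the number of those below $\Sigma-\epsilon$ is $o(|\ln\epsilon|)$. If $\lambda_1<0$, there are infinitely many eigenvalues $E_1\le E_2\le\dots<\Sigma$, and*
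$$\lim_{n\to\infty}(\Sigma-E_n)^{1/n}=e^{-2\pi/s},\qquad s=\sum_{\lambda_j<0}|\lambda_j|^{1/2}<\infty .$$

Thus no system of the form (1) produces levels faster than Efimov's law allows. Formula (2) determines the $\lambda_j$ uniquely. They are the eigenvalues of an operator built from finitely many zero energy solutions of the proper subsystems, so they do not depend on the $N$-body force $V_1$.

For two distinguishable spinless particles in $\mathbb R^3$ the $\lambda_j$ are the numbers $(l+\frac12)^2$, and (2) is the formula of Kirsch and Simon [22]. For three resonant particles and $\mu=0$, the limit in (2) is the one computed in [5].

We do not compute the $\lambda_j$ for particular models with $N\ge4$. We also do not decide finiteness when $\lambda_1=0$, where slower series such as the one in [14] belong.

## III. Tame Functions

"Definable" will mean definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [18]. By Zorn's lemma there is a maximal set $\mathbb K$ of germs at $+\infty$ of $C^1$ functions that contains $t$ and is closed under differentiation and under all definable functions of several variables. We fix one. Applying characteristic functions shows that every element is eventually positive, negative or zero. Hence every element is monotone and has a limit in $[-\infty,\infty]$. Diagonalization, orthogonalization and other definable operations can be performed over $\mathbb K$.

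A function with values in a Banach space will be called *integrable* if for large $t$ its norm is bounded by a decreasing integrable function. It is *negligible* if it is $O(t^{-k})$ for all $k$. We need two facts.

- **(K1)** A bounded element of $\mathbb K$ has an integrable derivative. Consequently, if $g\in\mathbb K$ is $O(t^{-j})$ with $j\ge0$, then $g'=O(t^{-j-1})$.
- **(K2)** $\mathbb K$ contains the primitives of its elements (Theorem 3 in the Appendix). If $0<w\in\mathbb K$, every $f=O(w)$ has a primitive that is $O(t^2w)$. Indeed, integrate from $\infty$ if $t^2w$ decreases, and from a finite point otherwise.

**Definition.** A function $f(t)$ with values in a Banach space is *tame* if for every $k$
$$f(t)=\Phi(g(t))+O(t^{-k}),$$
where $g\in\mathbb K^p$ tends to zero and $\Phi$ is a norm convergent power series. Here $p$, $g$ and $\Phi$ may depend on $k$.

A tame function has a limit $f(\infty)$. Tameness is preserved by bounded multilinear maps, and by inversion when $f(\infty)$ is invertible. A real function is tame exactly when it is bounded and, for each $k$, lies within $O(t^{-k})$ of an element of $\mathbb K$. A tame scalar function with a bounded primitive is integrable.

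**Lemma 1.** *Let $f$ be bounded on $\mathbb R$ and tame, and let $\theta>0$. In the norm $\sup_\sigma e^{-\theta|\sigma|}\|\cdot\|$, the function $t\mapsto f(t+\cdot)$ is tame and $f(t+\cdot)-f(t)$ is integrable. If $f$ is bounded and integrable, then $f(t+\cdot)$ is integrable in this norm.*

*Proof.* The region $|\sigma|>t/2$ is negligible. Elsewhere apply Taylor's formula to $\Phi(g(t+\sigma))$. By (K1) its $j$-th derivative is tame and $O(t^{-j})$, and the first derivative is integrable. The last statement is immediate. ∎

**Lemma 2.** *Let the operator function $Q(t,s)$ be bounded on $\mathbb R$ and tame in the norm $\sup_se^{\varepsilon|s|}\|\cdot\|$. Let $\mathbf A(t)$ have the kernel $Q(t+\sigma,\sigma'-\sigma)$. Let $Y_\theta$ have the norm $\|e^{\theta|\sigma|}f\|_{L^2}$, where $\theta$ ranges over a closed interval in $(-\varepsilon,\varepsilon)$. If $1-\mathbf A(t)$, for large $t$ and for $t=\infty$, has uniformly bounded inverses on these spaces, then the inverse is tame from $Y_\theta$ to $Y_{\theta'}$ for $\theta'<\theta$.*

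*The same holds if finitely many $t$-independent rows are added to the operator, or if it depends continuously on a compact parameter.*

*Proof.* Write $\mathbf A=\mathbf A_0+\mathbf A_1$, where $\mathbf A_0(t)$ is convolution with $Q(t,\cdot)$. Then $R_0=(1-\mathbf A_0)^{-1}$ is tame on each $Y_\theta$. By Lemma 1, $\mathbf A_1$ is tame and $O(1/t)$ from $Y_\theta$ to $Y_{\theta'}$. Now use
$$(1-\mathbf A)^{-1}=\sum_{j<k}(R_0\mathbf A_1)^jR_0+(R_0\mathbf A_1)^k(1-\mathbf A)^{-1},$$
dividing the loss $\theta-\theta'$ among the $k$ factors. ∎

The next theorem, proved in the Appendix, is what excludes oscillations.

**Theorem 2.** *Let $B(t)$ be a tame real matrix, and let $M(t)$ and $\Omega(t)$ be tame real bilinear forms, symmetric and antisymmetric respectively. Suppose that $M(\infty)>0$, that $\Omega(\infty)$ is nondegenerate, and that $B(\infty)$ has real spectrum. Suppose also:*

*(a) $\Omega(c,\tilde c)$ is constant for any two solutions of $c'=Bc$;*

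*(b) the form $M(Bc,\tilde c)-M(c,B\tilde c)-\Omega(c,\tilde c)$ is integrable;*

*(c) for some $C$ and all paths $c(t)$ with compact support far enough to the right,*
$$\int\bigl\{\Omega(c,r)+C|r|^2\bigr\}dt\ge0,\qquad r=c'-Bc.$$

*Then for each solution $c$ and each $k$ there is a vector $c_k$ over $\mathbb K$ with $c=c_k+O(t^{-k}|c_k|)$.*

## IV. Expansion in Virtual Levels of the Subsystems

From now on we absorb $\Sigma$ into $V_0$, so that $\Sigma=0$. Let $G^a\subset G$ consist of the permutations that preserve each cluster of $a$. Let
$$H^a=-\Delta_{X^a}+\sum_{b\subset a}V_b$$
act on $G^a$-invariant functions of $x^a$, and put $H_a=H^a-\Delta_{X_a}$. By the easy half of the HVZ theorem (separate the clusters along a generic direction of $X_a$ and symmetrize),
$$H^a\ge0\qquad(a\ne1). \tag{3}$$
Apart from (1), only (3) will be used, and it is inherited by subsystems. We call $H$ and each $H^a$ a *system*. The system under consideration is always denoted by $(X,H,G)$, and $1$ is its coarsest partition.

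**Lemma 3.** *For large $\Lambda$ the operator $L=H+\Lambda\langle x\rangle^{-2}$ satisfies*
$$L\ge100\langle x\rangle^{-2},\qquad \|x\cdot\nabla u\|_0^2\lesssim L[u]. \tag{4}$$
*If $H\ge0$ and $u$ is supported in $|x|\le\rho$, $\rho\ge1$, then*
$$\|x\cdot\nabla u\|^2\lesssim\rho^2H[u]+\|u\|^2. \tag{5}$$

*Proof.* Call $\varphi$ a cutoff of type $a\neq1$ and size $\rho\ge\frac12$ if it is $G^a$-invariant, $|\varphi|\le1$, $|\nabla\varphi|\lesssim1/\rho$, and on its support $|x^a|\lesssim\rho\lesssim|x^e|$ for all $e\not\subset a$. On this support $H-H_a=O(\rho^{-2})$.

Every point of the unit sphere has a neighborhood carrying such a cutoff, whose type is the largest $a$ with $x^a=0$ at that point. Dyadic dilates give a quadratic partition of unity outside a ball, with sizes $\rho_j\asymp|x|$. The IMS formula and (3) then give the first inequality in (4).

Next, take any family of such cutoffs with bounded overlap. Multiply it by a small constant, add its images under $G$, and complete it to a quadratic partition of unity by one invariant function. The IMS formula gives
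$$\sum_jH_{a_j}[\varphi_ju]\lesssim L[u]+\sum_j\rho_j^{-2}\|u\|^2_{L^2(\operatorname{supp}\varphi_j)}. \tag{6}$$

We prove the remaining claims by induction on $\dim X$. On $\operatorname{supp}\varphi_j$ write $x\cdot\nabla=x_a\cdot\nabla_a+x^a\cdot\nabla^a$. We have $-\Delta_{X_a}\le H_a$, and (5) holds for $H^a$. So (6) gives the second inequality in (4); on the remaining ball one uses that the potentials are bounded. Applying (4) to $\langle x\rangle u$ gives (5), because $H[\langle x\rangle u]\lesssim\rho^2H[u]+\|u\|^2$ by the IMS formula. ∎

We fix $\Lambda$, and let $\mathcal Q\subset\mathcal H$ be the completion of the invariant test functions in the form $L$. Lemma 3 controls commutators of $H$ with radial cutoffs. For solutions of $Hu=0$ it will be combined with the identity $H[wu]=\||\nabla w|u\|^2$.

Let $a\ne1$, and let $\psi\ne0$ solve $H^a\psi=0$. Put
$$n_\psi(t)=(\psi,\chi_t\psi)^{1/2},\qquad \psi_t=\psi/n_\psi(t),$$
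where $n_\psi>0$ by unique continuation. Fix a large integer $\nu$. Let $W_a$ be the space of scalar functions $f(y)$ in the Sobolev space of order $\nu$ on $X$ that are invariant under $O(X^a)$ and supported in
$$|y^a|\le1,\qquad|y^e|\ge2\quad\text{for all }e\not\subset a. \tag{7}$$
A *layer* of type $a$ at scale $t\ge0$ is a function
$$S_tf(x)=e^{-t\dim X_a/2}f(e^{-t}x)\,\psi_t(x^a),\qquad f\in W_a.$$
By (7), if two layers overlap, the type of the one at the smaller scale refines the type of the other.

Put $\mathcal D=\partial_t+x\cdot\nabla+\frac12\dim X$. For two families of functions $u(t),v(t)$ we define three *overlaps*:
$$\mathfrak m=(u,v),\qquad\mathfrak q=e^{2t}(u,Hv),\qquad\mathfrak b=(\mathcal Du,v)-(u,\mathcal Dv).$$

We can now state the induction hypothesis. A system with $H\ge0$ is called *regular* if the following holds for some $\gamma\in(0,1)$ and the space of virtual levels $Z=\{\psi:H\psi=0,\ \|\psi\|_\gamma<\infty\}$.

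**R1.** $\dim Z<\infty$, and $\inf_{\psi\in Z}\|u-\psi\|_\gamma\lesssim\|\langle x\rangle^2Hu\|_\gamma$ for compactly supported $u$.

**R2.** For $t\ge0$ one has $n_\psi(t+1)\lesssim n_\psi(t)$. There is a basis of $Z$ for which the matrix $(\psi_{i,t},\chi_t\psi_{j,t})$ has a uniformly bounded inverse.

**R3.** Regard the system as a proper subsystem $a$ of any larger one. Let $\psi\in Z^a$ and $\psi'\in Z^b$ be nonzero, $b\subset a$, and let $\nu$ be large. Consider the overlaps of the corresponding layers $S_tf$ and $S_{t-\sigma}f'$ as forms on $W_a\times W_b$. Then for some $\kappa<1$, in the norm $\sup_{\sigma\ge0}e^{-\kappa\sigma}\|\cdot\|$, the overlaps $\mathfrak m$ and $\mathfrak q$ are tame and $\mathfrak b$ is integrable.

In R3 the overlaps are set to zero for $\sigma>t$.

*From here through Sec. VI we assume that $X\ne\{0\}$ and that all proper subsystems are regular.*

For $t<0$ we define *free layers* by $e^{-t\dim X/2}f(e^{-t}x)$, with spin-valued $f$ in the Sobolev space of order $\nu$. Let $W$ be the direct sum of this space and of one copy of $W_a$ for each basis vector of each $Z^a$, $a\ne1$. We let $S_t:W\to L^2$ be the symmetrized sum of the layers that exist at scale $t$.

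Symmetrization sends layers to layers, so R3 applies to $S_t$. Moreover,
$$\|S_t\|+e^{2t}\|HS_t\|+\|\mathcal DS_t\|\lesssim1\qquad(t\neq0). \tag{8}$$
Indeed, $H-H_a=O(e^{-(2+\delta)t})$ on a layer, and $\nabla^af$ is a regular multiple of $y^a$. So only the derivative $x^a\cdot\nabla\psi$ occurs, and it is controlled by (5) and R2. By (8), the range $\sigma>t/2$ in R3 is always negligible.

Let $\mathbf W=L^2(\mathbb R;W)$, let $\mathbf W_\theta$ be the same space with the weight $e^{\theta|\sigma|}$, and set
$$F_tf=\int e^{t+\sigma}S_{t+\sigma}f(\sigma)\,d\sigma.$$
The operators $F_t$ differ from each other only by a shift of $\sigma$.

**Lemma 4.** *$F_t:\mathbf W\to\mathcal Q$ is bounded and onto.*

*Proof.* By (8), the $L$-product of the terms with indices $\sigma,\sigma'$ is $O(e^{-|\sigma-\sigma'|})$. This gives boundedness. It remains to represent a test function $u$ by coefficients of norm $\lesssim L[u]^{1/2}$.

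*Step 1: one subsystem.* Let $h=H^a$, let $w$ be a function of $x^a$, and let $\omega>0$. Put $t_*=-\frac12\ln(h+\omega^2)-C_0$ with a large constant $C_0$. Let $w_t$ be the spectral projection of $w$ onto $\{t_*-1\le t\le t_*\}$. Then $w=\int w_t\,dt$, and $w_t=0$ unless $\omega e^t\le e^{-C_0}$. Also
$$\|hw_t\|\lesssim e^{-2t}\|w_t\|,\qquad\int e^{-2t}\|w_t\|^2dt\lesssim h[w]+\omega^2\|w\|^2.$$
For $t\ge0$, R1 and (5) give $\psi^t\in Z^a$, linear in $w$, with
$$\|\chi_tw_t-\psi^t\|_\gamma\lesssim e^{-(1+\gamma)t}\|w_t\|.$$
Hence $n_{\psi^t}(t)\lesssim\|w_t\|$. On the shell $\langle x^a\rangle\asymp e^s$ the function $w_t-\chi_t\psi^t$ has $\|\cdot\|_0$-norm $\lesssim e^{-\gamma|s-t|}e^{-t}\|w_t\|$. Young's inequality gives
$$\Bigl\|w-\int_0^\infty\chi_t\psi^t\,dt\Bigr\|_0^2\lesssim h[w]+\omega^2\|w\|^2. \tag{9}$$

*Step 2: successive subtraction.* We subtract layers from $u$ in order of decreasing $\dim X^a$. We maintain the bound
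$$L[v]+\sum_e\|\langle x^e\rangle^{-1}v\|^2\lesssim L[u] \tag{10}$$
for the remainder $v$, where the sum runs over the partitions already treated. At the start only $e=1$ occurs, and (10) is (4).

To treat $a$, put $\rho(x_a)=\min_{e\not\subset a}|(x_a)^e|$. Take a Whitney partition of unity $\eta_j$ on $\{\rho\ge1\}\subset X_a$, subordinate to balls $B(y_j,\rho_j/10)$ with $\rho_j=\rho(y_j)$. Let $\tilde\eta_j$ equal 1 on these balls and be supported in their doubles. Put $\varphi_j=\eta_j(x_a)\chi_0(10x^a/\rho_j)$. On $\operatorname{supp}\varphi_j$ we have $\min_{b\supsetneq a}\langle x^b\rangle\lesssim\rho_j$. So (6) and (10) give
$$\sum_j\bigl(H_a[\varphi_jv]+\rho_j^{-2}\|\varphi_jv\|^2\bigr)\lesssim L[u].$$

Apply Step 1 to the Fourier transform of $\varphi_jv$ in $x_a$, with $\omega^2=|p_a|^2+\rho_j^{-2}$. Transform back and multiply by $\tilde\eta_j$. The terms $\tilde\eta_j\chi_t\psi^t$ have $e^t\le e^{-C_0}\rho_j$, and $\psi^t$ has momenta $|p_a|\le e^{-t}$. By R2 they are layers of type $a$, and their total coefficient norm is $\lesssim L[u]^{1/2}$.

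Subtract these layers. The new remainder satisfies the bound with the weight $\langle x^a\rangle^{-1}$. This follows from (9), and from the inequality $\langle x^a\rangle\gtrsim\min_{b\supsetneq a}\langle x^b\rangle$ on the support of $1-\sum\varphi_j$. The subtracted function satisfies the bounds for all $e\not\subset a$, since $|x^e|\gtrsim\rho_j$ on its $j$-th part. We may therefore treat all $a$ of the same dimension at once and then symmetrize.

After $a=0$ has been treated, (10) bounds $v$ in $L^2$, and hence in the Sobolev space of order one. Its Littlewood–Paley decomposition is an expansion in free layers. ∎

## V. The System at Infinity

Let $T=\Lambda L^{-1}\langle x\rangle^{-2}$, a bounded nonnegative operator in $\mathcal H$. For $|\gamma|\le5$ put $L_\gamma=\langle x\rangle^\gamma L\langle x\rangle^{-\gamma}$. By (4) this form is bounded and coercive on $\mathcal Q$. So $T$ is bounded in the norms $\|\cdot\|_\gamma$, and
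$$u=Tu+L^{-1}Hu$$
whenever $\|u\|_\gamma$ and $\|\langle x\rangle^2Hu\|_\gamma$ are finite. With $\partial=x\cdot\nabla+\frac12\dim X-1$ we have, also for complex $\gamma$,
$$L_\gamma=L+\langle x\rangle^{-2}(2\gamma\partial-\gamma^2)\qquad(|x|\ge\tfrac12). \tag{11}$$

Let $\mathbf L_\gamma(t)$ be the operator on $\mathbf W$ with the form $(F_tf,L_\gamma F_tf')$. By Lemma 4 it vanishes on $\operatorname{Ker}F_t$ and is coercive on the orthogonal complement. Let $\mathbf L_\gamma(t)^+$ be its inverse on that complement, extended by zero. Then, with the adjoint taken in $\mathcal H$,
$$\langle x\rangle^\gamma T\langle x\rangle^{-\gamma}=\Lambda F_t\mathbf L_\gamma(t)^+F_t^*. \tag{12}$$

**Lemma 5.** *There is $\theta_0>0$ such that for $-\theta_0\le\theta'<\theta\le\theta_0$ the forms $(F_tf,F_tf')_0$ and $(F_tf,\partial F_tf')_0$, and the operators $\mathbf L_\gamma(t)$ and $\mathbf L_\gamma(t)^+$, define tame maps from $\mathbf W_\theta$ to $\mathbf W_{\theta'}$. The operators $\mathbf L_\gamma(t)^+$ are uniformly bounded on $\mathbf W_\theta$.*

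*Proof.* Layers of nonnegative scale are supported in $|y|\ge2$. Multiplication by a function of $\tau-t$ with bounded derivatives therefore acts on their coefficients boundedly and independently of $t$. The same holds for $|y|^{-2}$. So R3 applies to the forms $(\cdot,\cdot)_0$ and $L$. By (11) with $\gamma=\pm i$, the form $(u,\partial v)_0$ is a combination of $(e^{\pm i\tau}u,Le^{\pm i\tau}v)$, so R3 applies to it as well.

By Lemma 1, all these kernels have the form required in Lemma 2, with any $\varepsilon<1-\kappa$. The operator $\mathbf L^+_\gamma$ is the integral of $z^{-1}(z-\mathbf L_\gamma)^{-1}$ over a fixed contour around the nonzero spectrum. On this contour the resolvents are uniformly bounded. These bounds pass to $t=\infty$, since $\mathbf L_\gamma(t)$ and its adjoint converge strongly. They persist on $\mathbf W_\theta$ for small $\theta$, because conjugation by $e^{\theta|\sigma|}$ changes the operator by $O(\theta)$. Now apply Lemma 2. ∎

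Let $\mathcal H_\infty$ be the Hilbert space obtained from $\mathbf W$ with the seminorm $\lim\|F_tf\|_0$, and let $F_\infty:\mathbf W\to\mathcal H_\infty$ be the natural map. We say that $u(t)$ converges to $F_\infty f$ if $\|u(t)-F_tf\|_0\to0$.

The operator $T$, the multipliers $w(\tau-t)$ and the shifts $u(t)\mapsto u(t+s)$ preserve convergence. They therefore define bounded operators on $\mathcal H_\infty$. The shifts and the multipliers $e^{i\xi\tau}$ are strongly continuous groups satisfying the Weyl relations. By the Stone–von Neumann theorem,
$$\mathcal H_\infty=L^2(\mathbb R_\tau;\mathfrak h),$$
and they act there as translations and multiplications.

**Lemma 6.** *There is a self-adjoint operator $A\ge100-\Lambda$ with compact resolvent, acting in a subspace of $\mathfrak h$, such that*
$$T_\infty=\Lambda(-\partial_\tau^2+A+\Lambda)^{-1},$$
*extended by zero on the complement. For $w\in C_0^\infty(\mathbb R)$ the eigenvalues of $w(\tau-t)Tw(\tau-t)$ converge to those of $wT_\infty w$.*

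*Proof.* Let $u=F_tf$ and $v=F_tf'$, where $f$ and $f'$ are smooth and compactly supported. The overlap $\mathfrak b$ of $|x|^{-1}u$ and $|x|^{-1}v$ equals
$$((\partial_t+\partial)u,v)_0-(u,(\partial_t+\partial)v)_0.$$
It is integrable by R3 and convergent by Lemma 5, so its limit is zero. Since $\partial_t$ becomes $-\partial_\tau$ in the limit,
$$\lim(F_tf,\partial F_tf')_0=(F_\infty f,\partial_\tau F_\infty f'). \tag{13}$$
By (4) and density this extends to all $f,f'\in\mathbf W$.

Put $T^\xi=e^{-i\xi\tau}Te^{i\xi\tau}$. The resolvent identity, (11) and (13) give
$$T_\infty-T^\xi_\infty=\Lambda^{-1}T_\infty^\xi(-2i\xi\partial_\tau+\xi^2)T_\infty .$$
The operator $T_\infty$ commutes with translations, so it is a Fourier multiplier $T(\eta)\ge0$. The last identity says that
$$T(\eta)-T(\eta')=\Lambda^{-1}(\eta'^2-\eta^2)T(\eta')T(\eta)$$
for almost all $\eta,\eta'$. This is the resolvent equation in the variable $\eta^2$, and it gives the stated form of $T_\infty$.

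In $wF_t$ the layers with $\sigma<-R$ contribute $O(e^{-R})$. The others have bounded $\sigma$ and $y$. They depend on $\sigma$ in a Lipschitz way and are bounded by $\sup|f|$, so Rellich's theorem applies to them uniformly in $t$. Hence $F_t^*w^2F_t$ converges in norm to a compact operator. By (12) the eigenvalues converge and $wT_\infty w$ is compact. The latter forces $A$ to have compact resolvent. ∎

Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $A$.

**Proposition 1.** *Formula (2) holds, with $\Sigma=0$. For $\mu<\lambda_1$ the number of negative eigenvalues is finite.*

*Proof.* The case $\mu\le-\Lambda$ is trivial. Let $\mu>-\Lambda$, and put $s(\mu)=\sum_j(\mu-\lambda_j)_+^{1/2}$.

For the upper bound, apply the IMS formula with windows in $\tau$ of length $l+\sqrt l$ and spacing $l$. This replaces $\mu$ by $\mu'=\mu+C/l$. The region $|x|^2\ge(\Lambda+\mu')/\epsilon$ contributes nothing. A fixed ball contributes $O(1)$. There remain $|\ln\epsilon|/(2l)+O(1)$ windows.

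Let $w=1$ on a window and $w=0$ at distance one from it. By the Birman–Schwinger principle, the window contributes at most the number of eigenvalues of $wTw$ above $\Lambda/(\Lambda+\mu')$. By Lemma 6, for distant windows this is at most the number of nonpositive eigenvalues of
$$-\partial_\tau^2+A+\Lambda-(\Lambda+\mu')w^2.$$
That number is $ls(\mu)/\pi+o(l)$, and it is zero if $\mu'<\lambda_1$. Now let $l\to\infty$.

For the lower bound, fix $\mu'<\mu$. The form $-\partial_\tau^2+A-\mu'$ is negative on a space of smooth functions supported in $(0,l)$, of dimension $ls(\mu')/\pi-O(1)$. We may take their values in the span of finitely many eigenvectors of $A$. Each such function is $T_\infty\phi$ for some $\phi$.

Approximate $\phi$ by $F_\infty f$ and put $v=TF_tf$. Then $L[v]=\Lambda(F_tf,TF_tf)_0$ and $\|v\|_0^2$ approximate the corresponding limiting forms. Cut $v$ off outside $-1<\tau-t<l+1$. The IMS error is small, because the limit vanishes outside $(0,l)$.

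Thus every distant window supports a space of the above dimension on which
$$H-\mu\langle x\rangle^{-2}\le-(\mu-\mu')\langle x\rangle^{-2}.$$
Use disjoint windows in the region $|x|^2<(\mu-\mu')/\epsilon$. Then let $l\to\infty$ and $\mu'\to\mu$. ∎

We next write $Hu=0$ as an equation on a sequence of shells. Fix a small $\theta>0$. Let $\mathcal E\subset\mathbf W_\theta$ consist of the coefficients supported in $\sigma\le0$, $\frac14\le e^\sigma|y|\le2$. With $\chi^+=\chi$ and $\chi^-=1-\chi$, define for $t\ge0$
$$\Pi(t)u=\Lambda\sum_\pm\zeta_t^2e^{\mp5(\tau-t)}\,\mathbf L_{\pm5}(t)^+F_t^*\bigl[e^{\pm5(\tau-t)}\chi_t^\pm u\bigr]\in\mathcal E.$$
Here the first factor acts on coefficients and annihilates those with $\sigma>0$. By (12), $F_t\Pi(t)=\zeta_t^2T$.

If $v$ is supported near $\tau=t+s$, the component $\sigma$ of $F_t^*v$ is $O(e^{\sigma-s}\|v\|_0)$, and it vanishes for $\sigma>s+C$. Together with Lemma 5 this gives
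$$\|\Pi(t)u\|\lesssim\|e^{-4|\tau-t|}u\|_0.$$
It also shows that $\mathcal K(t,s)=\Pi(t)F_{t+s}:\mathcal E\to\mathcal E$ is tame in the norm $\sup_se^{4|s|}\|\cdot\|$.

Put $\Pi(t)=0$ for $t<0$. For $\mathcal E$-valued functions $z$ put $\mathbf Fz=\int_0^\infty F_tz(t)\,dt$. Then
$$\mathbf F\Pi=(1-\chi_0)T,$$
and $\mathbf K=\Pi\mathbf F$ has the kernel $\mathcal K$, set to zero for $t+s<0$.

Let $\mathbf K^\sharp$ have the kernel $\mathcal K(t,s)$ for $t\ge t_0$ and $\mathcal K(\infty,s)$ for $t<t_0$. For large $t_0$ it is close in norm to $\mathbf K_\infty=\Pi_\infty\mathbf F_\infty$, uniformly for all weights whose logarithm is 3-Lipschitz. Since $\mathbf F_\infty\Pi_\infty=T_\infty$, the operators $1-\mathbf K_\infty$ and $1-T_\infty$ have isomorphic kernels and cokernels. The latter operator is explicit by Lemma 6.

**Lemma 7.** *R1 holds for every $\gamma\in(0,1)$ with $\gamma^2\notin\sigma(A)$. The assumption $H\geq0$ is not needed.*

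*Proof.* With the weight $e^{-\gamma t}$ the operator $1-T_\infty$ is invertible. Hence $R=(1-\mathbf K^\sharp)^{-1}$ exists for large $t_0$. We have
$$(1+\mathbf FR\Pi)(1-\mathbf F\Pi)=1-\mathbf FR(\mathbf K-\mathbf K^\sharp)\Pi,$$
$$(1-\mathbf F\Pi)u=\chi_0u+(1-\chi_0)L^{-1}Hu.$$
The function $(\mathbf K-\mathbf K^\sharp)\Pi u$ is supported in $t<t_0$ and is controlled by $\|u\|_3$. Therefore
$$\|u\|_\gamma\lesssim\|\langle x\rangle^2Hu\|_\gamma+\|u\|_3.$$
By local elliptic regularity the last norm is compact relative to the other two. So the kernel is finite-dimensional and the range is closed, which is R1. ∎

## VI. N-Particle System at Critical Coupling

**Proposition 2.** *If $H\ge0$ and all proper subsystems are regular, then the system is regular.*

R1 is Lemma 7. Before proving R2 and R3 we need one more lemma. We say that a family $e(t)$ *has an expansion* if
$$e(t)=e^{-t}F_tz(t)=\int_{-\infty}^0e^\sigma S_{t+\sigma}z(t,\sigma)\,d\sigma,$$
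where $z$ is tame in $\mathcal E$, and the first two derivatives of $e(t)$ in $L^2$ are polynomially bounded.

**Lemma 8.** *If $e(t)$ has an expansion, then its overlaps with the layers $S_{t-\sigma}$ have the properties listed in R3. For two such families, $\mathfrak m$ is tame and $\mathfrak b$ is integrable.*

*Now regard the system as a proper subsystem $a$ of a larger one, and multiply $e(t)$ by $e^{-t\dim X_a/2}f(e^{-t}x)$. Suppose that $f$ is $O(X^a)$-invariant, and that on the shell it is supported where $|x^e|\ge|x^a|$ for all $e\not\subset a$. Then the statement about layers of types $b\subsetneq a$ still holds, with bounds linear in a sufficiently high Sobolev norm of $f$ on the shell.*

*Proof.* For $\mathfrak m$ and $\mathfrak q$, integrate the overlaps in R3 against the coefficients, using Lemma 1. The coefficients decay like $e^{-(1+\theta)|\sigma'|}$ in the $L^2$ sense. Up to an arbitrarily small loss, the overlap $\mathfrak q$ is therefore bounded by
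$$\int_0^\infty e^{-(1+\theta)s}e^{2\min(s,\sigma)}e^{\kappa|s-\sigma|}\,ds\lesssim e^{\kappa'\sigma},$$
where $\kappa'<1$. The other integrals converge faster.

For $\mathfrak b$ it suffices to prove that
$$\mathcal De=\int e^\sigma(\mathcal DS_{t+\sigma})z(t,\sigma)\,d\sigma+\text{an integrable family in }L^2. \tag{14}$$
Near a given $t$, discard the negligible part $\sigma<-t/2$. Replace $z$ by an approximant $\Phi(g(t))$ of high order. For the resulting family $\tilde e$, (14) follows from (K1).

The $j$-th derivative of a layer in $t$ costs $e^{j|\sigma|}$ for $j\le2$, so $\tilde e$ is bounded in $C^{1+\theta}$. Since $e-\tilde e=O(t^{-k})$, interpolation gives $\partial_t(e-\tilde e)=O(t^{-2})$ for large $k$. Also $x\cdot\nabla(e-\tilde e)=O(t^{-k})$ by (4). This proves (14).

Finally, multiplication by $f$ turns each layer of the expansion into a layer of the larger system, of the same type and scale. The support condition on $f$ guarantees (7). This map on coefficients is bounded and independent of $t$, and multiplication by $f(e^{-t}x)$ commutes with $\partial_t+x\cdot\nabla$. So the same argument applies. ∎

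*Proof of Proposition 2.* By Proposition 1, $A\ge0$.

*Step 1: solutions at infinity.* Choose a closed interval in $(1,2)$ that contains no $\sqrt{\lambda_j}$, and let $\beta$ be its midpoint. Let $n$ be the number of $\lambda_j<\beta^2$.

With the weight $e^{-\beta|t|}$, the operator $1-\mathbf K_\infty$ is onto. Its kernel has dimension $2n$ and corresponds to the solutions of $u''=Au$ of moderate growth. Choose $2n$ functionals $\ell$ that are coordinates on this kernel, given by integration against smooth compactly supported functions of $t$. Then $(1-\mathbf K_\infty,\ell)$ is invertible. For large $t_0$ so is $(1-\mathbf K^\sharp,\ell)$, together with all its translates.

Thus $\mathcal C=\operatorname{Ker}(1-\mathbf K^\sharp)$ has dimension $2n$. For $z\in\mathcal C$ put $c(t)=\ell(z(t+\cdot))$. By Lemma 2,
$$z(t+\cdot)=\mathcal P(t)c(t),$$
with $\mathcal P$ tame. Differentiating the test functions gives
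$$c'=B(t)c, \tag{15}$$
where $B$ is tame and $B'$ is bounded. The eigenvalues of $B(\infty)$ are the numbers $\pm\sqrt{\lambda_j}$ with $\lambda_j<\beta^2$.

The function $u=\mathbf Fz$ satisfies $u=Tu$ for $|x|>e^{t_0}$, and hence $Hu=0$ there. For a smooth radial function $w_t=w(e^{-t}|x|)$ supported in $\frac14\le e^{-t}|x|\le2$, we get
$$w_tu=F_t\bigl(\mathcal P_w(t)c(t)\bigr), \tag{16}$$
where $\mathcal P_w:\mathbb C^{2n}\to\mathcal E$ is tame and linear in $w$.

*Step 2: the hypotheses of Theorem 2.* For two such solutions with data $c,\tilde c$ at time $t$, put
$$M(c,\tilde c)=(\zeta_tu,\zeta_t\tilde u)_0,\qquad\Omega(c,\tilde c)=(\zeta_t\partial u,\zeta_t\tilde u)_0-(\zeta_tu,\zeta_t\partial\tilde u)_0.$$
These forms are tame by (16) and Lemma 5. By (13) their limits are the local mass and the Wronskian for $u''=Au$. So $M(\infty)>0$ and $\Omega(\infty)$ is nondegenerate. We apply Theorem 2 to their real parts, regarding $\mathbb C^{2n}$ as a real space.

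The form $\Omega$ is the flux of a conserved current, which gives (a).

The map $e(t):c\mapsto|x|^{-1}\zeta_tu$ has an expansion. Along a solution, $\mathcal D(e(t)c(t))=|x|^{-1}\zeta_t\partial u$. Therefore
$$\Omega(c,\tilde c)=\mathfrak b(ec,e\tilde c)+M(Bc,\tilde c)-M(c,B\tilde c),$$
where $c$ and $\tilde c$ are held fixed in $\mathfrak b$. Lemma 8 gives (b).

For (c), take a compactly supported path $c(t)$. Let $u_t$ be the solution with data $c(t)$ at time $t$. Then $\dot u_t=\partial_tu_t$ is the solution with data $r(t)=c'-Bc$ at time $t$. Put
$$U=\int\zeta_t^2u_t\,dt=-\int\chi_t\dot u_t\,dt.$$
Since $\int\dot u_t\,dt=0$, we have $HU=-\int[H,\chi_t]\dot u_t\,dt$. On the support of $\zeta_t$,
$$\|U-u_t\|_0\lesssim\int_{|s-t|\le1}|r(s)|\,ds,$$
and $\|\langle x\rangle^2[H,\chi_t]\dot u_t\|_0\lesssim|r(t)|$ by Lemma 3. Integration by parts gives $-(u_t,[H,\chi_t]\dot u_t)=\Omega(c,r)$. Hence
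$$0\le H[U]\le\int\bigl\{\operatorname{Re}\Omega(c,r)+C|r|^2\bigr\}dt.$$
So Theorem 2 applies to (15).

*Step 3: virtual levels.* Let $\psi\in Z$ be nonzero. Then $T\psi=\psi$, so $(1-\mathbf K^\sharp)\Pi\psi=O(e^{-3|t|})$. The operator $1-\mathbf K^\sharp$ is invertible with the weight $e^{\beta t}$, after increasing $t_0$ if necessary. So $\Pi\psi$ differs from an element of $\mathcal C$ by a function that is square integrable with this weight. Let $c(t)$ be the data of that element. Then
$$w_t\psi=F_t\bigl(\mathcal P_w(t)c(t)+O(e^{-\beta t})\bigr). \tag{17}$$

If $c=0$, then $\|\zeta_t\psi\|$ decays exponentially. If $c\ne0$, then $|c|\gtrsim e^{-\beta't}$ for some $\beta'<\beta$, so the error in (17) is exponentially small relative to $|c|$. In this case $\|\zeta_t\psi\|\asymp e^t|c|\lesssim n_\psi$, because $B$ is bounded. In both cases
$$\omega_\psi=(\ln n_\psi^2)'=\|\zeta_t\psi_t\|^2$$
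is bounded. This gives the first part of R2.

We have $\partial_t(\psi,\chi_t\psi')=(\zeta_t\psi,\zeta_t\psi')$. Insert (17), apply Theorem 2, and integrate using (K2). For each $k$ this gives a germ $g_k$, with real and imaginary parts in $\mathbb K$, such that
$$(\psi,\chi_t\psi')=g_k+O(t^{-k}n_\psi n_{\psi'}).$$
Consequently $\omega_\psi$, $e^tc/n_\psi$ and
$$\Gamma=(\psi_t,\chi_t\psi'_t),\qquad\Theta=(\zeta_t\psi_t,\zeta_t\psi'_t)$$
are tame. The family $w_t\psi_t$ has an expansion, and $n_\psi/n_{\psi'}$ has a limit in $[0,\infty]$.

The flux of the Wronskian of $\psi$ and $\psi'$ through any sphere is zero. So for radial $w,w'$,
$$\mathfrak b(w_t\psi_t,w'_t\psi'_t)=-\tfrac12(\omega_\psi-\omega_{\psi'})(w_t\psi_t,w'_t\psi'_t). \tag{18}$$
We claim that
$$(\omega_\psi-\omega_{\psi'})\Gamma\ \text{ is integrable.} \tag{19}$$

Put $Y^2=\omega_\psi+\omega_{\psi'}$. If $Y^2$ is integrable, there is nothing to prove. Otherwise $Y\ge1/t$ for large $t$. Then $\zeta_t\psi_t/Y$ and $\zeta_t\psi'_t/Y$ have expansions, since by (17) their coefficients stay bounded. A common real factor drops out of the derivative terms in $\mathfrak b$. So Lemma 8 and (18) show that $(\omega_\psi-\omega_{\psi'})\Theta/Y^2$ is integrable.

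Next, $\Gamma'=\Theta-\frac12Y^2\Gamma$ is tame with a bounded primitive, and hence is integrable. Now (19) follows from
$$(\omega_\psi-\omega_{\psi'})\Gamma=2\,\frac{\omega_\psi-\omega_{\psi'}}{Y^2}\,(\Theta-\Gamma').$$

The growth rates of $n_\psi$ define a flag in $Z$. Choose a basis adapted to it. For vectors of different growth, $\omega_\psi-\omega_{\psi'}$ is not integrable, so $\Gamma(\infty)=0$ by (19). A nonzero combination of basis vectors of equal growth has that same growth, so the corresponding block of $\Gamma(\infty)$ is nonsingular. This proves R2.

*Step 4: proof of R3.* Now regard the system as the subsystem $a$ of a larger one. We may assume $\sigma\le t/2$. We may also replace $H$ by $H_a$ on the first layer, with an exponentially small error. We have $\psi_t=\alpha(t,s)\psi_{t-s}$, where
$$\alpha(t,s)=\exp\Bigl(-\tfrac12\int_{t-s}^t\omega_\psi\Bigr).$$
Factor out $e^{-s\omega_\psi(t)/2}$, and use Lemma 1 together with $\omega_\psi\ge0$. This shows that $\alpha$ is tame and $\partial_t\alpha$ is integrable in the norm $\sup_{s\ge-1}e^{-\theta's}|\cdot|$, for every $\theta'>0$.

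*The case $b\subsetneq a$.* The second layer is supported in $|x^a|\ge2e^{t-\sigma}$. Insert $1=\int_{-1}^\sigma\zeta^2_{t-s}(x^a)\,ds$ on the common support. The part of $S_tf$ on the shell $t-s$ is $\alpha(t,s)$ times a family to which Lemma 8 applies at time $t-s$, uniformly in $s$. Its overlaps are bounded by $e^{\kappa(\sigma-s)}$. Integration over $s$, with Lemma 1, gives the claims for $\mathfrak m$ and $\mathfrak b$.

For $\mathfrak q$ the change of scale produces an extra factor $e^{2s}$, which must be cancelled. For $s\ge1$ let $f_0(y)=f(y_a)$, and for $s<1$ let $f_0=0$. Take a shell cutoff $w$ equal to 1 near the support of $\zeta$. Since $H^a\psi=0$, on the shell $t-s$ we have
$$H_aS_tf=H_a\bigl(w_{t-s}S_t(f-f_0)\bigr)-e^{-2t}S_t(\Delta f_0).$$
By rotation invariance, $f-f_0=O(e^{-2s})$ on that shell, together with its rescaled derivatives. This cancels the factor $e^{2s}$. The support condition of Lemma 8 holds for $f_0$ there, because $|y^a|\le1\le|y^e|$. The factor $\zeta^2_{t-s}$ is absorbed into the second layer, and Lemma 8 applies to both terms.

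*The case $b=a$.* Put $t'=t-\sigma$. Integration over $x_a$ gives
$$\mathfrak m=\alpha(t,\sigma)\,\bigl(\psi_{t'},\Phi(e^{-t'}x^a)\psi'_{t'}\bigr).$$
Here $\Phi$ is radial, is supported in the unit ball, and is bounded with its derivatives by $\|f\|\|f'\|$.

Since the radial flux vanishes, $\mathfrak q$ has the same form, with the product of the two coefficient functions replaced by the product of their gradients. The new $\Phi$ is again bounded. To see this, integrate by parts in $x_a$ and use $\nabla^af=O(|y^a|)$. For the same reason,
$$\mathfrak b=-\tfrac12\bigl(\omega_\psi(t)-\omega_{\psi'}(t')\bigr)\mathfrak m.$$

Write $\Phi=\Phi(0)\chi_0+\Phi_1$. The first term gives $\Phi(0)\Gamma(t')$, which is tame and satisfies (19). Decompose $\Phi_1$ into shells $t'-s$, on which it is $O(e^{-s})$. Each shell gives an overlap of two expansions, to which Lemma 8 and (18) apply. By Lemma 1, changing the argument of $\omega_\psi$ or $\omega_{\psi'}$ costs only an integrable term. Integration over $s$ proves R3. ∎

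## VII. Proof of Main Theorem

The system with $X^0=\{0\}$ is regular. Indeed, $Z^0=\operatorname{Ker}V_0$, the overlaps $\mathfrak m$ and $\mathfrak q$ are constant up to exponentially small terms, and $\mathfrak b=0$.

By (3), Proposition 2 and induction on $\dim X^a$, all proper subsystems of $H$ are regular. There are finitely many systems, so at each step $\nu$ can be taken large enough for all of them. Proposition 1 now gives (2) and the finiteness for $\mu<\lambda_1$. Lemma 7 gives the last statement of Theorem 1. ∎

## Appendix: Differential Equations in Hardy Fields

A set or function depending on $t$ is said to be *over $\mathbb K$* if it is obtained from a definable one by inserting parameters from $\mathbb K$. We use cell decomposition, definable choice, and the fact that fiberwise continuous definable functions are piecewise continuous [19].

We also use Levinson's theorem ([23], Ch. 3, Theorem 8.1). Let $D=\operatorname{diag}(d_i)$ be real, with each $d_i-d_j$ of constant sign, and let $R\in L^1$. Then $z'=(D+R)z$ has a basis of solutions $(e_i+o(1))\exp\int d_i$.

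**Theorem 3.** *(i) A solution for large $t$ of a scalar equation $z'=f(t,z)$, with $f$ over $\mathbb K$ and polynomial or Lipschitz in $z$, lies in $\mathbb K$.*

*(ii) Let $D$ be a diagonal matrix over $\mathbb K$. Let $f(t,z)$ be over $\mathbb K$ and Lipschitz in $z\in\mathbb R^m$, with an integrable constant $\rho(t)$. Then all solutions of $z'=Dz+f(t,z)$ lie in $\mathbb K^m$.*

*Proof.* Suppose that a solution eventually avoids each set over $\mathbb K$ of dimension less than $m$. By connectedness it eventually stays in one cell of any $C^1$ cell decomposition. The germs $F(g,z)$, with $F$ definable and $g\in\mathbb K^p$, are then $C^1$. By the equation they are closed under differentiation. Maximality gives $z\in\mathbb K^m$.

So a solution outside $\mathbb K^m$ meets some set $Z_t$ over $\mathbb K$, of dimension less than $m$, at arbitrarily large times.

In case (i) this means that $z-g$ has arbitrarily large zeros for some $g\in\mathbb K$. At these zeros $(z-g)'=f(t,g)-g'$, which is an element of $\mathbb K$. It cannot have the same strict sign at consecutive zeros. So it vanishes, and $z=g$ by uniqueness.

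We prove (ii) by induction on $m$. Suppose that $z\notin\mathbb K^m$.

*Step 1.* For every $g\in\mathbb K^m$ there is a nonzero $e\in\mathbb K^m$ with $z-g=e+o(|e|)$.

Indeed, $v=z-g$ solves $v'=Dv+r+Rv$, where $r\in\mathbb K^m$ and $|R|\le\rho$. By (i), all solutions of $v'=Dv+r$ lie in $\mathbb K^m$. They have finitely many orders of magnitude. Let $v_p$ be one of the least order. The pair $(v-v_p,|v_p|)$ solves a diagonal system with an integrable perturbation; omit the last entry if $v_p=0$. Levinson's theorem gives
$$v=v_p+v_0+o(|v_p|+|v_0|),\qquad v_0'=Dv_0.$$
By minimality $|v_p|+|v_0|\lesssim|v_p+v_0|$, so we can take $e=v_p+v_0$.

Let $\mathcal S\subset\mathbb K$ be the set of all the resulting $|e|$. Replacing $g$ by $g+e$ shows that each $w\in\mathcal S$ admits a $w'\in\mathcal S$ with $w'=o(w)$.

*Step 2.* Call a set $Z_t$ over $\mathbb K$ *close* if $\operatorname{dist}(z,Z_t)=O(w)$ for all $w\in\mathcal S$. The set found at the beginning is close. Indeed, $\operatorname{dist}(g,Z_t)\in\mathbb K$ is at most $|z-g|$ at arbitrarily large times, and so it is $O(|z-g|)$ by Step 1. For the same reason, a set that is not close has distance from $z$ much larger than some $w\in\mathcal S$. So a finite union is close only if one of its members is.

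Take a close set of the least dimension $j$. By Step 1, $0<j<m$. After subdividing it according to the largest minor of its tangent plane, we may assume that it is the graph of a $C^1$ map $\Psi$ over an open subset of a coordinate $j$-plane. The derivative of $\Psi$ is bounded by a constant depending only on $m$.

The frontier of the graph has smaller dimension, so it is not close. Hence there is a point $g\in\mathbb K^m$ of the graph such that $|z-g|$ is much smaller than the distance $R_0$ from $g$ to the frontier. Following segments, we see that $\Psi$ is defined and Lipschitz on a ball of radius comparable to $R_0$ around the projection of $g$. Extend $\Psi$ from this ball by nearest point projection. Writing $z=(z_1,z_2)$, we obtain
$$z_2-\Psi(z_1)=O(w)\quad\text{for all }w\in\mathcal S.$$

*Step 3.* It follows that $z_1$ solves
$$\tilde z'=D_1\tilde z+f_1\bigl(t,\tilde z,\Psi(\tilde z)\bigr) \tag{20}$$
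up to an error that is $O(\rho w)$ for all $w\in\mathcal S$.

Let $I$ be the set of $i\le j$ such that $\exp\int d_i=O(w)$ for all $w\in\mathcal S$. For $i\in I$, the function $w\exp(-\int d_i)$ eventually increases. For $i\notin I$ it decreases to zero, provided $w\lesssim w_0$ for a suitable $w_0\in\mathcal S$.

Write the integral equations for $\tilde z-z_1$, integrating from a finite point for $i\in I$ and from $\infty$ otherwise. They form a contraction in the norm $\sup|\cdot|/w_0$. For a smaller $w$, the fixed point satisfies the same equations on a later half-line, with added terms $C_i\exp\int d_i$, $i\in I$. These equations are a contraction for both $w_0$ and $w$. So $\tilde z-z_1=O(w)$ for all $w\in\mathcal S$.

By the induction hypothesis applied to (20), $g=(\tilde z,\Psi(\tilde z))\in\mathbb K^m$. Then $z-g=O(w)$ for all $w\in\mathcal S$, contrary to Step 1. ∎

**Lemma 9.** *Let $B$ be a bounded $m\times m$ matrix over $\mathbb K$ such that all solutions of $c'=Bc$ lie in $\mathbb K^m$. There is $k_0=k_0(m)$ with the following property. If $R=O(t^{-k})$ and $k>k_0$, then every solution of $c'=(B+R)c$ equals $c_0+O(t^{k_0-k}|c_0|)$ for some $c_0\in\mathbb K^m$. If $R$ is over $\mathbb K$, then $c\in\mathbb K^m$.*

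*Proof.* Orthogonalizing a fundamental matrix makes the system triangular, and it remains bounded by (K1). Solve it from the bottom up using (K2). This gives a fundamental matrix $U\operatorname{diag}(\exp\int d_i)$, where $U$ is unipotent and $U^{\pm1}=O(t^{C(m)})$.

In the variables $z=U^{-1}c$ the perturbed system is $z'=Dz+O(t^{2C(m)-k})z$. The last claim is Theorem 3. In general, Levinson's theorem gives $|z|\asymp w$ for some $w\in\mathbb K$. By (K2), $z$ then differs from a solution of $z'=Dz$ by $O(t^{2C(m)+2-k}w)$. ∎

**Lemma 10.** *Consider a bounded system over $\mathbb K$,*
$$u'=au+Qp,\qquad p'=bu-a^Tp,\qquad u,p\in\mathbb R^n. \tag{21}$$
*Suppose that $a$ is integrable, that $Q$ and $b$ are symmetric, and that $Q(\infty)>0$ and $b(\infty)\ge0$. Let $\Omega=p\cdot\tilde u-u\cdot\tilde p$. Suppose that condition (c) of Theorem 2 holds after adding $Ct^{-k}|c|^2$ to the integrand, where $k$ is large in terms of $n$. Then all solutions lie in $\mathbb K^{2n}$.*

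*Proof.* We use induction on $n$, for all maximal fields $\mathbb K$ at once. A change of time that lies in $\mathbb K$ and tends to infinity turns $\mathbb K$ into another such field.

*Step 1.* A symplectic rescaling makes $Q=1$, and a shear removes the symmetric part of $a$. The antisymmetric part is removed by the orthogonal solution of $O'=aO$, which is over $\mathbb K$ by Theorem 3. The system becomes $u''=bu$, with a new bounded symmetric $b$ and $b(\infty)\ge0$.

Put $B=b+t^{1-k}$ and $\mathcal A=-\partial_t^2+B$. Taking $p=u'$ in (c) gives
$$(u,\mathcal Au)+C\|\mathcal Au\|^2\ge0$$
for $u$ supported in a half-line $(t_1,\infty)$. The Dirichlet realization of $\mathcal A$ has nonnegative essential spectrum. If it had infinitely many negative eigenvalues, a combination of eigenfunctions with eigenvalues in $(-1/C,0)$ would satisfy $u'(t_1)=0$ and violate this inequality. Hence $\mathcal A\ge0$ on some half-line. By Lemma 9 it suffices to treat $u''=Bu$.

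*Step 2.* Put $b_0=n^{-1}\operatorname{tr}B$. The scalar operator $-\partial_t^2+b_0$ is nonnegative on a half-line. So its solutions are eventually nonzero, and they lie in $\mathbb K$ by Theorem 3(i) applied to the Riccati equation.

Take a solution $\phi$ with $s=\int\phi^{-2}\to\infty$. The substitution $u=\phi w$ gives $w_{ss}=B_1w$. Here $B_1=\phi^4(B-b_0)$ is traceless, and the form is still nonnegative.

Let $e(s)$ be a unit eigenvector over $\mathbb K$ for the lowest eigenvalue of $B_1$. Then $de/ds=o(1/s)$. Testing the form on multiples of $e$ bounds this eigenvalue below by $-(\frac14+o(1))s^{-2}$. Since $B_1$ is traceless, $s^2B_1$ is bounded.

Take $\ln s$ as the new time $t$, and put $w=s^{1/2}v$. We obtain $v''=B_2v$ with a nonnegative form, where $B_2=\frac14+s^2B_1$. The limit $B_2(\infty)$ is nonnegative and has trace $n/4$. Condition (c) holds, because
$$\int\Omega(c,r)=\int\bigl\{|v'|^2+v\cdot B_2v-|p-v'|^2\bigr\}.$$

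*Step 3.* Diagonalize $B_2$ by an orthogonal matrix over $\mathbb K$, whose derivative is integrable. Split the variables into a fast block, where the eigenvalues have positive limits, and a slow block, where they tend to zero. The slow block has dimension less than $n$.

The two limiting blocks have disjoint spectra. So a symplectic transformation $e^\Xi$ over $\mathbb K$ removes the leading off-diagonal terms. By (K1), each such step gains a factor $1/t$ and changes the diagonal blocks by integrable terms. After finitely many steps the off-diagonal terms are $O(t^{-k'})$, with $k'$ as large as we please.

The fast block can be diagonalized up to an integrable term, so Theorem 3 applies to it. The slow block has the form (21). It inherits condition (c), with the added term $Ct^{-k'}|c|^2$, so the induction hypothesis applies to it. Lemma 9 restores the off-diagonal terms. ∎

*Proof of Theorem 2.* Replace $B$, $M$ and $\Omega$ by approximants over $\mathbb K$ of high order $k$. By (a) the derivative $\Omega'$ is tame, so we can approximate it simultaneously. Write $\approx$ for equality up to integrable terms. By (K1), a bounded change of frame over $\mathbb K$ with bounded inverse transforms $B$ by similarity, up to such terms.

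In an $M$-orthonormal frame write $B=S+J$, with $S$ symmetric and $J$ antisymmetric. Condition (b) says that $\Omega(c,\tilde c)\approx2\,Jc\cdot\tilde c$. Condition (a) then gives $SJ+JS\approx0$. At $t=\infty$ the matrix $B^2=S^2+J^2$ is nonnegative and $J$ is invertible. So $S$ is invertible as well.

The symmetric matrix $\Xi=SJ-JS$ is therefore invertible for large $t$, and it anticommutes with $S$ and $J$ up to integrable terms. In the splitting into positive and negative spectral subspaces of $\Xi$, the diagonal blocks of $B$ and $\Omega$ are thus integrable. Moreover,
$$\Omega(c,Bc)\approx2|Jc|^2+c\cdot\Xi c,$$
which is positive definite on the positive subspace.

Correct the two subspaces by integrable amounts to make them Lagrangian. Choose dual bases in them, with $p$ the coordinate on the positive one. By (a), the system now differs by $O(t^{1-k})$ from one of the form (21), with $a$ integrable and $Q(\infty)>0$. Also $b(\infty)\ge0$, since the spectrum of $B(\infty)^2$ is nonnegative. Condition (c) survives with an added term $Ct^{1-k}|c|^2$.

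By Lemma 10, all solutions of this system lie in $\mathbb K$. Since $k$ is arbitrary, Lemma 9 completes the proof. ∎
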